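\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\ind}{\mathrm{ind}}
\newcommand{\tr}{\mathrm{tr}_\Gamma}
\newcommand{\ran}{\mathrm{ran}\,}
\newcommand{\eps}{\varepsilon}

\title{On the growth of Morse numbers\\ of negatively curved manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that, in even dimensions, the volume of a closed negatively curved manifold of bounded geometry is at most polynomial in the number of critical points of any Morse function on it. More generally, the degree of a map $N\to M$ to an even-dimensional closed aspherical manifold with hyperbolic fundamental group is at most polynomial in the number of cells of $N$. Up to the exponent, this extends to variable curvature an inequality of Gromov for hyperbolic manifolds. It fails in odd dimensions and in higher rank.

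The proof uses neither the Euler characteristic nor flat bundles. It rests on a reduction theory for unimodular Hermitian forms over the group ring. Maximizing a Fuglede--Kadison determinant produces generators whose Gram matrix decays exponentially, with bounds that depend only on the rank, and the top higher signature is then estimated as a spectral flow.

\medskip
\noindent\textbf{R\'esum\'e.} En dimension paire, le volume d'une vari\'et\'e compacte de courbure strictement n\'egative et de g\'eom\'etrie born\'ee est major\'e par un polyn\^ome en son nombre de Morse. Une majoration analogue vaut pour le degr\'e des applications vers une telle vari\'et\'e. La preuve repose sur une th\'eorie de la r\'eduction des formes hermitiennes sur l'alg\`ebre d'un groupe hyperbolique.
\end{abstract}

\section{Introduction}

Let $M$ be a closed Riemannian manifold of dimension $2n$. Given $\kappa\geq 1$ and $\eps>0$, we call $M$ a \emph{$(\kappa,\eps)$-manifold} if its sectional curvatures lie in $[-\kappa^2,-1]$ and its injectivity radius is at least $\eps$. Closed manifolds are assumed smooth and connected. For a closed manifold $N$, let $\mu(N)$ be the least number of cells in a CW complex homotopy equivalent to $N$. Every Morse function on $N$ has at least $\mu(N)$ critical points.

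\begin{theorem}\label{thm:main}
Let $D>\max\{1,(n-\frac12)\kappa\}$. There is a constant $C=C(n,\kappa,\eps,D)$ such that, for every map $f:N\to M$ between closed oriented $2n$-manifolds whose target is a $(\kappa,\eps)$-manifold,
$$|\deg f|\cdot\vol(M)\leq C\,\mu(N)^D .$$
\end{theorem}

For targets of constant curvature, Gromov \cite[\S $8\frac12$]{Gromov} obtained such a bound with $D=1$, by twisting the signature of $N$ with flat indefinite bundles in the manner of Lusztig \cite{Lusztig}. In the same place he raised the general problem of comparing the simplicial norm of a homology class with the rank of a Hermitian form that represents it. In variable curvature there is no reason for the required flat bundles to exist, and to our knowledge no bound at all on the degree in terms of $\mu(N)$ was known for general $M$. We expect Theorem \ref{thm:main} to hold with $D=1$, but we do not prove this.

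The nerve of a covering by small balls shows that $\mu(M)$ is at most linear in the volume; compare Gromov's linear bound for the Betti numbers \cite{BGS}. Applying the theorem to the identity map, of the orientation cover if necessary, we get a converse. The last assertion below then follows from Cheeger's finiteness theorem.

\begin{corollary}\label{cor:volume}
There is $C=C(n,\kappa,\eps,D)$ such that every $(\kappa,\eps)$-manifold of dimension $2n$ satisfies
$$C^{-1}\vol(M)^{1/D}\leq\mu(M)\leq C\,\vol(M).$$
In particular, for each $b$, only finitely many of them, up to diffeomorphism, carry a Morse function with at most $b$ critical points.
\end{corollary}

For locally symmetric spaces, lower bounds of this kind come from homology. By \cite{ABB1,ABB2}, normalized Betti numbers converge to the $L^2$-Betti numbers of the symmetric space along locally convergent sequences, and the middle one is positive when the Euler characteristic is not zero. In variable curvature the same route leads to the conjectures of Hopf and Singer, for which we refer to \cite{KKL}. For $2n\leq4$ the Gauss--Bonnet integrand has a sign \cite{Chern}, so that Corollary \ref{cor:volume} is classical in these dimensions; this argument says nothing about degrees. By a different method, Avramidi and Delzant \cite{AD} showed that a hyperbolic manifold needs many cells once its injectivity radius is large.

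When the target is fixed, only the large-scale geometry matters.

\begin{theorem}\label{thm:hyperbolic}
Let $M$ be a closed oriented aspherical $2n$-manifold with word hyperbolic fundamental group. There are constants $C,D$ such that $|\deg f|\leq C\mu(N)^D$ for every closed oriented $2n$-manifold $N$ and every map $f:N\to M$.
\end{theorem}

The cyclic covers of a mapping torus have boundedly many cells. Hence no finite cover of such an $M$ fibers over the circle, as the Hopf conjecture predicts in the Riemannian case.

The same observation shows that the parity and curvature assumptions are needed. If $Y$ is a closed fibered hyperbolic $3$-manifold, its cyclic covers $Y_j$ have unbounded degree and bounded $\mu$. So do the covers $Y_j\times Y_j$ of the $6$-dimensional locally symmetric space $Y\times Y$. The second example also shows that $\mu(N)$ does not bound the simplicial volume of $N$ in even dimensions, so our theorems do not follow from the positivity of the simplicial volume of $M$.

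\section{The main ideas and the proof}

A cell structure on $N$ yields a Hermitian matrix of size $2\mu(N)$ over the group ring of $\pi_1(M)$, and $\deg f$ is an index attached to this matrix. The difficulty is that nothing is known about the entries: they may involve arbitrarily long group elements with arbitrarily large coefficients. We replace the given basis by a redundant generating set that is almost extremal for a variational problem, in the spirit of Lewis's change of density \cite{Lewis}. Its Gram matrix almost commutes with functions on the boundary, with a Schatten bound that depends only on the size of the original matrix. Summability of such commutators, for a fixed element of the group ring, is familiar from \cite{EN}.

Throughout, $M=\Gamma\backslash X$ is a closed oriented aspherical Riemannian $2n$-manifold with $\Gamma$ hyperbolic, and $o\in X$ is a base point. We write $(y|y')_x=\frac12(d(x,y)+d(x,y')-d(y,y'))$. Fix $\delta$ such that, in every geodesic triangle $xyy'$, the points of $[x,y]$ and $[x,y']$ at a common distance $t\leq(y|y')_x$ from $x$ are at most $\delta$ apart. Fix $h$ and $C_0$ such that closed balls satisfy $\vol\,B(x,r)\leq C_0e^{hr}$.

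\subsection{Hermitian forms and their index at infinity}

Let $W$ be the space of finitely supported functions $\Gamma o\to\C^m$, a free $\C\Gamma$-module of rank $m\geq1$, and let $H$ be its $\ell^2$-completion. A \emph{unimodular form of rank $m$} is a $\Gamma$-equivariant linear bijection $Q:W\to W$ that is symmetric for the $\ell^2$ inner product. Both $Q$ and $Q^{-1}$ have finite propagation, meaning that their matrix entries vanish at pairs of points that are far enough apart. They extend to bounded operators on $H$.

\begin{definition}
Fix $k\geq1$ and $\alpha,L>0$. A \emph{symbol at $x\in X$} is a function $u:X\to U(k)$ such that
$$\|u(y)-u(y')\|\leq Le^{-\alpha(y|y')_x}\qquad(y,y'\in X).$$
\end{definition}

A symbol has a continuous boundary value $u_\infty:\partial X\to U(k)$. Whenever a symbol is present, all function spaces are tensored with $\C^k$ and $u$ acts by multiplication. It commutes modulo compact operators with $Q$, hence with the positive spectral projection $P$ of $Q$. We may therefore set
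$$\ind(Q,u)=\text{the Fredholm index of }PuP:\ran P\to\ran P .$$

We say that $u$ is a \emph{Bott symbol} if the connecting map $\partial:K^1(\partial X)\to K^0_c(X)$ sends $[u_\infty]$ to the Bott class of a small ball in $X$, up to sign.

\begin{proposition}\label{prop:form}
For every closed oriented $2n$-manifold $N$ and every map $f:N\to M$, there is a unimodular form $Q$ of rank $2\mu(N)$ such that $\ind(Q,u)=\pm2^n\deg f$ for every Bott symbol $u$.
\end{proposition}

\begin{proof}
Let $\tilde f:\tilde N\to X$ be the lift of $f$ to the induced $\Gamma$-cover. It is proper, of degree $\deg f$. Let $\mathcal D$ be the signature operator of $\tilde N$. We use three classical facts.

(i) Let $F$ be the cellular $\C\Gamma$-chain complex obtained from a finite complex homotopy equivalent to $N$. Poincar\'e duality makes $F$ an algebraic Poincar\'e complex, and its class in the projective $L$-group of $\C\Gamma$ is the symmetric signature \cite{Mishchenko}. Since $2$ is invertible, this class is represented by a nonsingular $(-1)^n$-Hermitian form on a projective module $V$ that is a quotient of $F_n^*\oplus F_{n+1}$. This is the instant surgery obstruction of \cite[Proposition 4.3]{Ranicki}. Multiplying by $\sqrt{-1}$ if $n$ is odd, we get a Hermitian form $b$ on $V$.

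(ii) Over $C^*_r\Gamma$ the form $b$ splits into a positive and a negative definite part. The difference of their classes in $K_0(C^*_r\Gamma)$ is, up to sign, the equivariant index of $\mathcal D$; see \cite{KM,HR}.

(iii) The assignment $[P]\mapsto\mathrm{index}(PuP)$ is a homomorphism $\tau_u:K_0(C^*_r\Gamma)\to\Z$. It is obtained by forgetting equivariance and pairing the $K$-theory of the Roe algebra of $X$ with $[u_\infty]\in K^1(\partial X)$. Its value on the index of $\mathcal D$ is, up to sign, the pairing of $\tilde f_*[\mathcal D]$ with $\partial[u_\infty]$; see \cite[Chapter 5]{Roe}. For a Bott symbol, the index formula for the twisted signature operator gives the value $\pm2^n\deg f$.

Take a complex with $\mu(N)$ cells, and choose $V'$ with $V\oplus V'$ free of rank $\mu(N)$. Let $Q$ be the sum of two copies of $b$ and the hyperbolic form on $V'\oplus V'^*$. As $V\cong V^*$, the underlying module is free of rank $2\mu(N)$. By (ii) and (iii), $\tau_u([P]-[1-P])=\pm2^{n+1}\deg f$. Also $\tau_u([P]+[1-P])=0$, because $u$ is invertible. The proposition follows.
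\end{proof}

Our aim is now to bound $\ind(Q,u)$ in terms of $m$ alone. Fix $p\geq2$ and $q>0$ such that
$$\beta:=\alpha-4q\quad\text{satisfies}\quad p\beta>h .$$
The letter $C$ denotes constants that depend only on $n,\delta,h,C_0,k,\alpha,L,p,q$, on bounds for the curvature of $M$ and on a lower bound for its injectivity radius. They never depend on $Q$ or $m$. For a $\Gamma$-invariant measure $\vartheta$ on $X$, we write $\vartheta(M)$ for the mass of a fundamental domain.

\begin{theorem}\label{thm:key}
For every unimodular form $Q$ of rank $m$, there is a $\Gamma$-invariant measure $\vartheta$ on $X$ with $\vartheta(M)\leq Cm$ such that, for every $x\in X$ and every symbol $u$ at $x$,
$$|\ind(Q,u)|\leq C\,\Xi(x),\qquad\text{where}\quad
\Xi(x)=m^{p/2-1}\sum_{r=0}^\infty(1+r)^pe^{-p\beta r}\,\vartheta\big(B(x,r+\delta+3)\big).$$
\end{theorem}

A ball of radius $R$ contains at most $Ce^{hR}$ points of each $\Gamma$-orbit. Therefore any such measure satisfies
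\begin{equation}\label{eq:ball}
\vartheta(B(x,R))\leq Cme^{hR},
\end{equation}
and $\Xi(x)\leq Cm^{p/2}$. The next three subsections prove Theorem \ref{thm:key}.

\subsection{Reduction of Hermitian forms}

We use two weights,
$$w_0(t)=e^{4qt},\qquad w_1(t)=e^{2qt}(1+t)^{-2}\qquad(t\geq0).$$
Note that $C^{-1}\leq w_1\leq w_0$.

Let $e_1,\dots,e_m$ be the standard basis of $W$, supported at $o$, and let $\eta>0$ be small. A \emph{frame} consists of the $m$ \emph{fixed} pairs $(o,\eta e_a)$ together with a finite list of \emph{extra} pairs $(y_i,\varphi_i)\in X\times W$. The point $y_i$ is a position that we assign to $\varphi_i$. It need not be near the support of $\varphi_i$.

The $\Gamma$-translates of all these pairs form a family $(y_\lambda,\varphi_\lambda)$, indexed by a free $\Gamma$-set $\Lambda=\Lambda_0\sqcup\Lambda_1$, where $\Lambda_0$ comes from the fixed pairs and $\Lambda_1$ from the extra ones. In distances, Gromov products and symbols we write $\lambda$ for $y_\lambda$. We put $w_\lambda=w_j$ for $\lambda\in\Lambda_j$. Define
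$$s:\ell^2(\Lambda)\to H,\quad sc=\sum_\lambda c(\lambda)\varphi_\lambda,\qquad S=ss^*,\qquad G=s^*Qs .$$
These operators are equivariant and have finite propagation. We have $S=\eta^2+S_1$, where $S_1\geq0$ is the contribution of the extra pairs. The operator $G$ is the Gram matrix of the frame.

In the following \emph{energies}, each sum is over $\Gamma$-orbits of ordered pairs $(\lambda,\lambda')$, and $d=d(\lambda,\lambda')$:
\begin{gather*}
\E_0=\sum_{\Lambda_0\times\Lambda_0}(1+d)\,w_0(d)\,|G(\lambda,\lambda')|^2,\\
\E_1=\sum_{\Lambda_0\times\Lambda_1}w_0(d)\,|G(\lambda,\lambda')|^2,\qquad
\E_2=\sum_{\Lambda_1\times\Lambda_1}w_1(d)\,|G(\lambda,\lambda')|^2 .
\end{gather*}
The first is $\eta^4$ times a number independent of the frame. We fix $\eta$ so that $\E_0\leq1$. Finally, for $x\in X$ and $\psi\in W$, let
$$\|\psi\|_x^2=\sum_{\lambda\in\Lambda}w_\lambda(d(x,\lambda))\,|\langle Q\psi,\varphi_\lambda\rangle|^2 .$$

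\begin{proposition}[Reduction]\label{prop:reduction}
There is a frame such that $\E_1+2\E_2\leq m$ and
\begin{equation}\label{eq:division}
\langle S^{-1}\psi,\psi\rangle\leq3\,\|\psi\|_x^2\qquad\text{for all }x\in X,\ \psi\in W.
\end{equation}
\end{proposition}

The left side of (\ref{eq:division}) is the least value of $\|c\|^2$ subject to $sc=\psi$. So a vector that pairs weakly with the frame is a small combination of frame vectors.

\begin{proof}
Let $\tr$ be the von Neumann trace, so that $\tr(1_H)=m$. Consider the function
$$\Phi=\tr\log S-\E_1-\E_2$$
on the set of frames. In this proof, $B$ denotes constants that may depend on $M,Q,\eta$ and $q$, but not on the frame. Since $\E_1\geq\eta^2\sum_i\|Q\varphi_i\|^2$, we have $\tr S_1=\sum_i\|\varphi_i\|^2\leq B\E_1$. Jensen's inequality gives $\tr\log S\leq m\log(\eta^2+B\E_1/m)$. Hence $\Phi$ is bounded above.

We claim that there is $\gamma_0>0$, independent of the frame, such that $\Phi$ can be increased by at least $\gamma_0$ whenever (\ref{eq:division}) fails. Suppose that $\|\psi\|_x=1$ and $\langle S^{-1}\psi,\psi\rangle>3$. Translating, we may assume that $x$ lies in a fixed compact set. The terms of $\|\psi\|_x^2$ indexed by $\Lambda_0$, and the finite propagation of $Q^{-1}$, show that the functions
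$$a(y)=e^{2qd(x,y)}|Q\psi(y)|,\qquad b(y)=e^{2qd(x,y)}|\psi(y)|$$
have $\ell^2$-norm at most $B$.

The group $\Gamma$ has the rapid decay property \cite{Jolissaint,Harpe}: convolution by a function supported in the ball of radius $r$ has operator norm at most a polynomial in $r$ times the $\ell^2$-norm of that function. Dually, $\sum_{|\gamma|\leq r}|\langle a,\gamma b\rangle|^2$ is at most a polynomial in $r$ times $\|a\|^2\|b\|^2$. Summing the first statement over spheres, we see that the operator $U:\ell^2(\Gamma)\to H$, $\delta_\gamma\mapsto\gamma\psi$, has norm at most $B$. By the triangle inequality, $|\langle Q\psi,\gamma\psi\rangle|\leq e^{-2qd(x,\gamma x)}\langle a,\gamma b\rangle$. So the second statement gives
$$\sum_{\gamma\in\Gamma}w_1(d(x,\gamma x))\,|\langle Q\psi,\gamma\psi\rangle|^2\leq\sum_{\gamma\in\Gamma}e^{-2qd(x,\gamma x)}\langle a,\gamma b\rangle^2\leq B .$$

Now add the extra pair $(x,\sqrt t\,\psi)$ to the frame. Its pairings with the old vectors increase $\E_1+\E_2$ by at most $2t\|\psi\|_x^2=2t$, and its pairings with its own translates add at most $Bt^2$. The operator $S$ becomes $S+tUU^*$. By the multiplicativity of the Fuglede--Kadison determinant \cite{FK}, $\tr\log S$ increases by
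$$\tr\log(1+tU^*S^{-1}U)\geq t\,\langle S^{-1}\psi,\psi\rangle-\tfrac12t^2\eta^{-4}\|U\|^4\geq3t-Bt^2 .$$
Altogether $\Phi$ increases by at least $t-Bt^2$. Taking $t=1/(2B)$ proves the claim.

Choose a frame with $\Phi>\sup\Phi-\gamma_0$. Multiply all its extra vectors by $\sqrt t$, where $t\geq0$ maximizes $\tr\log(\eta^2+tS_1)-t\E_1-t^2\E_2$. This does not decrease $\Phi$, so the new frame satisfies (\ref{eq:division}) by the claim. If $t=0$, its energies $\E_1$ and $\E_2$ vanish. Otherwise the derivative in $t$ vanishes, which says that for the new frame
$$\E_1+2\E_2=\tr(S^{-1}S_1)\leq m .\qedhere$$
\end{proof}

From now on the frame is the one given by Proposition \ref{prop:reduction}.

\subsection{The Gram matrix and functions on the boundary}

We first spread the energy along geodesics. Choose, equivariantly, a geodesic from $\lambda$ to $\lambda'$ for each ordered pair in $\Lambda$. Put $d=d(\lambda,\lambda')$, and let $z_j(\lambda,\lambda')$ be the point of this geodesic at distance $j$ from $\lambda$. Define
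$$\vartheta=\sum_{\lambda,\lambda'}\ \sum_{j=0}^{\lfloor d\rfloor}w_\lambda(j)\,w_{\lambda'}(d-j)\,|G(\lambda,\lambda')|^2\cdot\big(\text{unit mass at }z_j(\lambda,\lambda')\big).$$
The sum $\sum_jw_\lambda(j)w_{\lambda'}(d-j)$ is at most $(1+d)w_0(d)$ if both indices lie in $\Lambda_0$. It is at most $Cw_0(d)$ if exactly one does, by comparison with a geometric series. It is at most $Cw_1(d)$ if neither does, because $\sum_j(1+j)^{-2}(1+d-j)^{-2}\leq C(1+d)^{-2}$. Hence
$$\vartheta(M)\leq C(\E_0+\E_1+\E_2)\leq Cm .$$

Fix $x\in X$ and a symbol $u$ at $x$. Let $\omega(\lambda)=w_\lambda(d(x,\lambda))$, and let $L_\pm$ be the Hilbert spaces of functions on $\Lambda$ with norms
$$\|c\|_\pm^2=\sum_\lambda\omega(\lambda)^{\pm1}|c(\lambda)|^2 .$$
They are dual to each other under the unweighted pairing, and $u$ acts isometrically on both.

\begin{lemma}\label{lem:schatten}
The commutator $[G,u]$ maps $L_-$ to $L_+$. As such, its Schatten $p$-norm satisfies $\|[G,u]\|_p^p\leq C\,\Xi(x)$.
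\end{lemma}

\begin{proof}
We must estimate the operator on $\ell^2(\Lambda)$ with matrix
$$Z(\lambda,\lambda')=\omega(\lambda)^{1/2}\omega(\lambda')^{1/2}\,G(\lambda,\lambda')\,\big(u(\lambda')-u(\lambda)\big).$$
For a pair $(\lambda,\lambda')$, put $g=(\lambda|\lambda')_x$ and $j=\lfloor(x|\lambda')_\lambda\rfloor$. Then $0\leq j\leq d$, and the distances $d(x,\lambda)$ and $d(x,\lambda')$ are within $1$ of $g+j$ and $g+d-j$ respectively. Both weights satisfy $w(t')\leq Ce^{4qg}w(t)$ for $t,t'\geq0$ with $t-1\leq t'\leq t+g+1$. It follows that
\begin{equation}\label{eq:entry}
\|Z(\lambda,\lambda')\|^2\leq Ce^{-2\beta g}\,w_\lambda(j)\,w_{\lambda'}(d-j)\,|G(\lambda,\lambda')|^2 .
\end{equation}

Write $Z=\sum_{r\geq0}Z_r$, where $Z_r$ keeps the entries with $\lfloor g\rfloor=r$. Let $A_r$ be a maximal $1$-separated subset of the sphere of radius $r$ about $x$. For each $\lambda$ with $d(x,\lambda)\geq r$, choose a geodesic $[x,\lambda]$, and choose $\pi(\lambda)\in A_r$ within distance $1$ of the point where it crosses this sphere. If $\lfloor g\rfloor=r$, then $\pi(\lambda)$ and $\pi(\lambda')$ are defined. Thinness of the triangle $x\lambda\lambda'$, at the vertices $x$ and $\lambda$, gives
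\begin{equation}\label{eq:thin}
d\big(\pi(\lambda),\pi(\lambda')\big)\leq\delta+2,\qquad d\big(\pi(\lambda),z_j(\lambda,\lambda')\big)\leq\delta+3 .
\end{equation}

For $z\in A_r$, let $Z_{r,z}$ consist of the rows of $Z_r$ with $\pi(\lambda)=z$. By (\ref{eq:entry}) and the second inequality in (\ref{eq:thin}), its Hilbert--Schmidt norm satisfies
$$\|Z_{r,z}\|_2^2\leq Ce^{-2\beta r}\,\vartheta(B(z,\delta+3)).$$
Since $p\geq2$, and $\vartheta(B(z,\delta+3))\leq Cm$ by (\ref{eq:ball}), we get
\begin{equation}\label{eq:loss}
\|Z_{r,z}\|_p^p\leq\|Z_{r,z}\|_2^p\leq Cm^{p/2-1}e^{-p\beta r}\,\vartheta(B(z,\delta+3)).
\end{equation}

By bounded geometry, $A_r$ can be partitioned into at most $C$ classes in each of which distinct points are more than $2\delta+4$ apart. By the first inequality in (\ref{eq:thin}), the matrices $Z_{r,z}$ in one class occupy disjoint sets of rows and disjoint sets of columns. The $p$-th powers of their Schatten norms therefore add. The balls $B(z,\delta+3)$ have bounded overlap, so
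$$\|Z_r\|_p^p\leq Cm^{p/2-1}e^{-p\beta r}\,\vartheta(B(x,r+\delta+3)).$$
Finally, H\"older's inequality gives $\big(\sum_r\|Z_r\|_p\big)^p\leq C\sum_r(1+r)^p\|Z_r\|_p^p$.
\end{proof}

\subsection{Spectral flow}

The next lemma is a general fact about operators. Its use for us is that it involves only dimensions of kernels, which can be estimated in any convenient norm.

\begin{lemma}\label{lem:flow}
Let $\Theta$ be a bounded operator on $H$ with $\Theta-u$ compact, and put $K=\Theta^*Q\Theta-Q$. Then
$$|\ind(Q,u)|\leq2\sum_{0<t\leq1}\dim\ker(Q+tK).$$
\end{lemma}

\begin{proof}
The operator $K$ is compact and self-adjoint. So $Q_t=Q+tK$ is self-adjoint and Fredholm, and $\nu(t)=\dim\ker Q_t$ vanishes for all but finitely many $t\in[0,1]$. Let $P_t$ be the spectral projection of $Q_t$ for $(0,\infty)$. Then $P_t-P$ is compact. Let $i(t)$ be the index of $P:\ran P_t\to\ran P$.

Given $t_0$, choose $a>0$ such that $[-a,a]$ contains no nonzero point of the spectrum of $Q_{t_0}$. For $t$ near $t_0$, the spectral projection of $Q_t$ for $(a,\infty)$ is norm continuous, and the one for $[-a,a]$ has rank $\nu(t_0)$. Thus $0\leq i(t)-i(t_0)\leq\nu(t_0)$. As $i(0)=0$ and $\nu(0)=0$, we conclude that $|i(1)|\leq\sum_{0<t\leq1}\nu(t)$.

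The operator $P\Theta:\ran P_1\to\ran P$ agrees with $(PuP)P$ modulo compact operators, so its index is $\ind(Q,u)+i(1)$. It remains to show that this index lies in $[-\nu(1),0]$.

Let $V_+$ and $V_-$ be the images under $\Theta$ of the positive and negative spectral subspaces of $Q_1=\Theta^*Q\Theta$. The operator $\Theta$ is bounded below on each of these spectral subspaces. Hence $V_\pm$ are closed, they are $Q$-orthogonal, and $Q$ is uniformly positive on $V_+$ and uniformly negative on $V_-$. In particular $\Theta$ is injective on $(\ker Q_1)^\perp$. Since $\Theta$ has index $0$, the sum $V_+\oplus V_-$ has codimension $\nu(1)$. The space $H$ is the direct sum of $V_+$ and its $Q$-orthogonal complement $V'$, so $V_-$ has codimension $\nu(1)$ in $V'$.

Now $P$ is injective on $V_+$, because $Q$ is negative on $\ker P$. If $0\neq\xi\in\ran P$ is orthogonal to $PV_+$, then $Q^{-1}\xi$ lies in $V'$. It also lies in $\ran P$, where $Q$ is positive, so it is not in $V_-$. Hence the cokernel of $P:V_+\to\ran P$ embeds in $V'/V_-$ and has dimension at most $\nu(1)$.
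\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:key}]
Let $H_\pm$ be the Hilbert spaces of functions on $\Gamma o$ with norms given by $\sum_yw_0(d(x,y))^{\pm1}|\psi(y)|^2$. They are dual to each other, we have $H_+\subset H\subset H_-$, and the first inclusion is compact. All adjoints below refer to the unweighted pairings.

Because of finite propagation, $Q^{\pm1}$ are bounded on $H_+$, and $s:L_-\to H_-$ and $s^*:H_+\to L_+$ are bounded. Because of the fixed pairs, $s:L_-\to H_-$ is onto, and
$$\|\psi\|_x=\|s^*Q\psi\|_+$$
is a Hilbert norm on $H_+$ equivalent to the given one. We have no control of the constants in these statements, and we will not need any. Let $E$ denote $H_+$ with the norm $\|\cdot\|_x$. By density, (\ref{eq:division}) holds on $E$.

Let $\rho:H_-\to L_-$ assign to $\psi$ the solution of $sc=\psi$ with the least norm $\|c\|_-$. We record two estimates that are uniform. First, $s^*S^{-1}\psi$ is one solution, so (\ref{eq:division}) gives
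\begin{equation}\label{eq:rho}
\|\rho\psi\|_-\leq C\,\|s^*S^{-1}\psi\|=C\,\langle S^{-1}\psi,\psi\rangle^{1/2}\leq C\,\|\psi\|_x\qquad(\psi\in E).
\end{equation}
Second, $\rho s$ is an orthogonal projection of $L_-$, so its adjoint $s^*\rho^*$ is a contraction of $L_+$. That is,
\begin{equation}\label{eq:rhostar}
\|Q^{-1}\rho^*v\|_x\leq\|v\|_+\qquad(v\in L_+).
\end{equation}

We now let the symbol act through the frame, by setting
$$\Theta=s\,u\,\rho=u+(su-us)\rho .$$
The matrix $su-us$ has finite propagation, and its entries in the row $y$ are $O(e^{-\alpha d(x,y)})$. As $\alpha>4q$, it maps $L_-$ boundedly to $H_+$. Therefore $\Theta$ preserves $H_+$, and $\Theta-u$ is compact on $H$.

Let $\psi,\psi'\in H_+$, and put $c=\rho\psi$ and $c'=\rho\psi'$. Then $Gc=s^*Q\psi$ and $Guc=s^*Q\Theta\psi$ both lie in $L_+$, and
$$\langle Q\psi,\psi'\rangle=\langle Gc,c'\rangle,\qquad\langle Q\Theta\psi,\Theta\psi'\rangle=\langle Guc,uc'\rangle .$$
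Subtracting, and using the density of $H_+$ in $H$, we find that
$$K=\Theta^*Q\Theta-Q=\rho^*\,u^*[G,u]\,\rho .$$
In particular $K$ maps $H$ into $H_+$. Hence, if $\psi\in H$ and $(Q+tK)\psi=0$ with $0<t\leq1$, then $\psi=-tQ^{-1}K\psi$ lies in $E$. If nonzero, it is an eigenvector, with eigenvalue $-1/t$, of the operator
$$T:\ E\xrightarrow{\ \rho\ }L_-\xrightarrow{\ u^*[G,u]\ }L_+\xrightarrow{\ Q^{-1}\rho^*\ }E .$$
By (\ref{eq:rho}), (\ref{eq:rhostar}) and Lemma \ref{lem:schatten}, $\|T\|_p^p\leq C\,\Xi(x)$. Weyl's inequality bounds the sum of the $p$-th powers of the moduli of the eigenvalues of $T$ by $\|T\|_p^p$. Since $|-1/t|\geq1$, we obtain
$$\sum_{0<t\leq1}\dim\ker(Q+tK)\leq C\,\Xi(x).$$
Lemma \ref{lem:flow} finishes the proof.
\end{proof}

\subsection{End of the proofs of Theorems \ref{thm:main} and \ref{thm:hyperbolic}}

Suppose first that $M$ is a $(\kappa,\eps)$-manifold. Then $\delta$ is universal, and we may take $h=(2n-1)\kappa$ with $C_0=C_0(n,\kappa)$. For $x\in X$, let $v_x(y)\in T_xX$ be the unit vector pointing to $y$, chosen arbitrarily if $y=x$. Let $\theta$ be the angle between $v_x(y)$ and $v_x(y')$. Comparison with the hyperbolic plane gives
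$$2\sinh d(x,y)\,\sinh d(x,y')\,\sin^2(\theta/2)\leq\cosh d(y,y').$$
So $|v_x(y)-v_x(y')|$ is at most a universal constant times $e^{-(y|y')_x}$ when $y$ and $y'$ are at distance at least $1$ from $x$. Otherwise $(y|y')_x\leq1$ and the same bound is trivial.

Identify $T_xX$ isometrically with $\mathbb R^{2n}$, and compose $v_x$ with Clifford multiplication $S^{2n-1}\to U(2^{n-1})$. The result is a symbol at $x$ with $\alpha=1$ and a universal $L$. It is a Bott symbol, since $X\cup\partial X$ is a closed ball, $v_x$ identifies $\partial X$ with $S^{2n-1}$, and Clifford multiplication generates $K^1(S^{2n-1})$.

Take $p=2D$. Then $p>\max\{2,h\}$, so we can choose $q>0$ with $p\beta>h$. Proposition \ref{prop:form} and Theorem \ref{thm:key}, with $m=2\mu(N)$, give
$$|\deg f|\leq C\,\Xi(x)\qquad\text{for every }x\in X,$$
with a measure $\vartheta$ that does not depend on $x$. Let $\mathcal F$ be a fundamental domain. Since $\vol$ and $\vartheta$ are both $\Gamma$-invariant,
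$$\int_{\mathcal F}\vartheta(B(x,R))\,dx=\int_{\mathcal F}\vol(B(y,R))\,d\vartheta(y)\leq Cme^{hR}.$$
Integrating over $\mathcal F$, we conclude that
$$|\deg f|\cdot\vol(M)\leq Cm^{p/2}\sum_{r\geq0}(1+r)^pe^{(h-p\beta)r}\leq C\,\mu(N)^D .$$
This proves Theorem \ref{thm:main}. The only step that is not linear in $m$ is (\ref{eq:loss}), where a Schatten norm was replaced by a Hilbert--Schmidt norm.

\medskip
For Theorem \ref{thm:hyperbolic}, give $M$ any Riemannian metric. It is enough to find one Bott symbol at $o$, for some $k,\alpha,L$. Indeed, we can then take $q=\alpha/8$ and $p$ large, and Proposition \ref{prop:form} and Theorem \ref{thm:key} give $|\deg f|\leq C\,\Xi(o)\leq C\mu(N)^{p/2}$.

By Bestvina and Mess \cite{BM}, a Rips complex $\mathcal R$ of $\Gamma$ with large parameter has a contractible compactification $\mathcal R\cup\partial\Gamma$. So the connecting map $K^1(\partial\Gamma)\to K^0_c(\mathcal R)$ is onto. As $\Gamma$ is torsion free, there is an equivariant homotopy equivalence $X\to\mathcal R$. It is a proper homotopy equivalence and a quasi-isometry, so it extends to the compactifications and identifies the boundaries. By naturality, $K^1(\partial X)\to K^0_c(X)$ is onto as well.

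Choose a continuous map $u_\infty:\partial X\to U(k)$ whose class is sent to the Bott class. After a small perturbation we may assume that it is Lipschitz for a visual metric, that is, $\|u_\infty(\xi)-u_\infty(\xi')\|=O(e^{-\alpha(\xi|\xi')_o})$ for some $\alpha>0$. By cocompactness, every $y\in X$ is at bounded distance from a complete geodesic, and hence from a geodesic ray issuing from $o$. Let $\xi_y$ be the endpoint of such a ray. Then $(\xi_y|\xi_{y'})_o\geq(y|y')_o-O(1)$, so $u(y)=u_\infty(\xi_y)$ is a symbol at $o$ with boundary value $u_\infty$. This proves Theorem \ref{thm:hyperbolic}.

\begin{thebibliography}{99}

\bibitem{ABB1} M. Abert, N. Bergeron, I. Biringer, T. Gelander, N. Nikolov, J. Raimbault, I. Samet, On the growth of Betti numbers of locally symmetric spaces, C. R. Math. Acad. Sci. Paris 349 (2011).

\bibitem{ABB2} M. Abert, N. Bergeron, I. Biringer, T. Gelander, N. Nikolov, J. Raimbault, I. Samet, On the growth of $L^2$-invariants for sequences of lattices in Lie groups, Ann. of Math. 185 (2017).

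\bibitem{AD} G. Avramidi, T. Delzant, Group rings and hyperbolic geometry, preprint (2023).

\bibitem{BGS} W. Ballmann, M. Gromov, V. Schroeder, Manifolds of nonpositive curvature, Progr. Math. 61, Birkh\"auser, 1985.

\bibitem{BM} M. Bestvina, G. Mess, The boundary of negatively curved groups, J. Amer. Math. Soc. 4 (1991).

\bibitem{Chern} S.-S. Chern, On curvature and characteristic classes of a Riemann manifold, Abh. Math. Sem. Univ. Hamburg 20 (1955).

\bibitem{EN} H. Emerson, B. Nica, K-homological finiteness and hyperbolic groups, J. Reine Angew. Math. 745 (2018).

\bibitem{FK} B. Fuglede, R. V. Kadison, Determinant theory in finite factors, Ann. of Math. 55 (1952).

\bibitem{Gromov} M. Gromov, Positive curvature, macroscopic dimension, spectral gaps and higher signatures, in: Functional analysis on the eve of the 21st century, Vol. II, Progr. Math. 132, Birkh\"auser, 1996.

\bibitem{Harpe} P. de la Harpe, Groupes hyperboliques, alg\`ebres d'op\'erateurs et un th\'eor\`eme de Jolissaint, C. R. Acad. Sci. Paris S\'er. I 307 (1988).

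\bibitem{HR} N. Higson, J. Roe, Mapping surgery to analysis I, II, K-Theory 33 (2005).

\bibitem{Jolissaint} P. Jolissaint, Rapidly decreasing functions in reduced $C^*$-algebras of groups, Trans. Amer. Math. Soc. 317 (1990).

\bibitem{KM} J. Kaminker, J. G. Miller, Homotopy invariance of the analytic index of signature operators over $C^*$-algebras, J. Operator Theory 14 (1985).

\bibitem{KKL} D. Kirstein, C. Kremer, W. L\"uck, Some problems and conjectures about $L^2$-invariants, arXiv:2311.17830.

\bibitem{Lewis} D. R. Lewis, Finite dimensional subspaces of $L_p$, Studia Math. 63 (1978).

\bibitem{Lusztig} G. Lusztig, Novikov's higher signature and families of elliptic operators, J. Differential Geom. 7 (1972).

\bibitem{Mishchenko} A. S. Mishchenko, Homotopy invariants of non-simply connected manifolds I. Rational invariants, Izv. Akad. Nauk SSSR Ser. Mat. 34 (1970).

\bibitem{Ranicki} A. Ranicki, The algebraic theory of surgery I. Foundations, Proc. London Math. Soc. 40 (1980).

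\bibitem{Roe} J. Roe, Coarse cohomology and index theory on complete Riemannian manifolds, Mem. Amer. Math. Soc. 104 (1993), no. 497.

\end{thebibliography}

\end{document}
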